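\documentclass[reqno,oneside]{amsart}
\usepackage[a4paper,textwidth=16.5cm,textheight=24cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{GL^+(3)}
\newcommand{\Sym}{\R^{3\times3}_{\rm sym}}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VS}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\hy}{\mathrm{hy}}
\newcommand{\weakly}{\rightharpoonup}
\newcommand{\defas}{\coloneqq}
\newcommand*{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\diver}{div}
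\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Visco-elastodynamics of simple solids]{Propagation of compactness in the frame-indifferent visco-elastodynamics of simple solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three-dimensional Kelvin--Voigt solids at large strains, with inertia, frame-indifferent stresses, and no higher gradients. The stored energy blows up under total compression, may have arbitrary polynomial growth, and is subject to no convexity condition. Ogden materials and multiwell energies are included. The viscosity is of power-law type with exponent $p>3$. We prove that no microstructure forms in finite time: if the data of a sequence of solutions converge strongly, then so do the deformation gradients at all later times. This also holds along a vanishing strain-gradient energy or a vanishing higher-order viscosity. We deduce the existence of global large-data solutions in which the constitutive law holds almost everywhere. The only remainder is a stress which is singular with respect to Lebesgue measure and is controlled by the energy. These solutions satisfy weak--strong uniqueness. An explicit neo-Hookean example shows that the singular stress cannot be removed from the compactness theorem. The proof rests on a relative energy estimate in thin tubes around almost every particle path.
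\end{abstract}

\maketitle

\section{Introduction}

The large-data theory of viscoelastic solids at finite strain has long been well developed in one space dimension \cite{Dafermos69,AntmanSeidman}. In several dimensions, the first difficulty is that the energy gives no compactness of the deformation gradient. For the viscous stress $\partial_t\nabla y$, {\sc Friesecke and Dolzmann} \cite{FD} discovered that compactness is nevertheless propagated from the initial data; see \cite{Demoulini,Tvedt,KLST} for further developments. These results need a viscous stress which is uniformly monotone in $\partial_t\nabla y$, and this is incompatible with frame indifference \cite{Antman}. They also need a semiconvex energy or a Lipschitz stress, which excludes a blow-up of the energy as $\det\nabla y\to0$. For frame-indifferent stresses, one has solutions near equilibria \cite{PF}, solutions for short times \cite{LM}, and measure-valued solutions \cite{Demoulini}, in which the deformation gradient is replaced by a Young measure. The lack of a satisfactory theory is discussed in \cite{Ball02,BS}.

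Recent progress has come from enriching the model. Weak solutions exist if the energy contains second gradients of the deformation \cite{FK,MR,BFK,BKS,Machill}, or if the dissipation contains second gradients of the velocity \cite{Roubicek}. The starting point of the present paper is the work of {\sc Almi, Badal, Friedrich, and Schwarzacher} \cite{ABFS}. They treat a system with inertia and heat transfer which has both regularizations, and they remove the one in the dissipation. The one in the energy has remained indispensable; see the recent accounts in \cite{Machill,BFHKM}. The situation is similar for viscoelastic fluids. There, propagation of compactness is known for models whose structure gives a square-integrable elastic stress \cite{LionsMasmoudi,Masmoudi}. For the Hookean model, whose stress is merely integrable, there are results for small data \cite{HuLin} and dissipative solutions with an unidentified defect \cite{Kalousek}.

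We study the isothermal model without either regularization. Let $y(t,\cdot)\colon\Om\to\Om$ be the deformation of a clamped body $\Om\subset\R^3$. Let $u$, $F$, and $\rho=1/\det F$ be the velocity, the deformation gradient, and the density, regarded as functions of the spatial point $x=y(t,X)$. The equations of motion are
\begin{equation}\label{system}
\partial_t y=u\circ y,\qquad
\partial_t(\rho u)+\diver(\rho u\otimes u)=\diver\big(\TT(F)+\VS(F,\sD u)\big)+g .
\end{equation}
Here $\TT(F)=\rho\,\partial_FW(F)F^T$ is the Cauchy stress of the stored energy $W$, $\sD u$ is the symmetric part of $\nabla u$, and $g$ is an external force. Our main hypothesis on $W$ is the growth condition $|\partial_FW(F)F^T|\le CW(F)$ of {\sc Ball} \cite{Ball02}. The model viscous stress is $\VS=(1+|\sD u|^2)^{(p-2)/2}\sD u$ with $p>3$.

Our main result, Theorem \ref{thm:compact}, is a frame-indifferent counterpart of the theorem of Friesecke and Dolzmann which respects the determinant constraint. Along any sequence of exact or regularized solutions with strongly convergent data, the deformation gradients converge strongly at every time, up to a subsequence. Thus the associated Young measures are Dirac masses. Moreover, concentrations of energy, stress, and dissipation are confined to Lebesgue null sets. This yields global solutions in which the absolutely continuous part of the stress is exactly $\TT(F)+\VS(F,\sD u)$; see Theorem \ref{thm:exist}. Singular parts of the stress are familiar from strain-limiting elasticity \cite{BBMS}. Theorem \ref{thm:example} shows that they do occur here: smooth solutions for a neo-Hookean material can converge to a motion in which a line segment carries a finite tension.

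Let us explain the idea of the proof. One would like to compare the approximations $(u_n,F_n)$ with their limit by the relative energy method of {\sc Dafermos} \cite{Dafermos79} and {\sc DiPerna} \cite{DiPerna}. This needs a Lipschitz limit velocity, whereas we only know that $\nabla u\in L^p$. However, along almost every particle path $\xi(t)$, the matrix $L(t)=\nabla u(t,\xi(t))$ is integrable in time. We therefore compare $F_n$ with the \emph{homogeneous} motion $\dot{\bar F}=L\bar F$, in a tube of radius $r$ around the path, and on the whole time interval at once. Let $A(r)$ be the average relative energy in this tube, in the limit $n\to\infty$. Energy enters the tube at a rate given by the stress times the deviation of the velocity from an affine field. The stress is only bounded in $L^1$. But for $p>3$ the velocity is classically differentiable almost everywhere, so the deviation is $o(r)$ in the supremum norm. The result is an inequality
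\begin{equation}\label{idea}
A(r/2)\le\eta(r)\,\big(1+A(r)\big),\qquad \eta(r)\to0\ \text{ as } r\to0,
\end{equation}
which forces $A(r)\to0$. No higher integrability of the stress is needed. Neither is convexity of $W$, because we can add to the relative energy a bounded penalty whose rate of change is absorbed by the viscosity.

Several ingredients have well-known relatives. Blow-up at Lebesgue points and decay of an excess are standard in the calculus of variations \cite{Evans,FM}. Maximal functions are integrated along trajectories of Sobolev vector fields in \cite{CDL,BJ}, and the one-sided estimate for exponents above the dimension is used in this way in \cite{CC}. Concentration measures are treated in the relative energy as in \cite{DST}.

We stress what is not proved. The restriction $p>3$ excludes linear viscous stresses, and we do not include the heat equation of \cite{ABFS}. We also do not settle the existence of weak solutions without singular stress. Theorem \ref{thm:example} shows that this class is not closed, but it does not show that it can be empty.

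Section \ref{sec:model} contains the assumptions and the main results. Section \ref{sec:reg} treats the regularized system. The estimate \eqref{idea} is proved in Section \ref{sec:tube}, and we pass to the limit in Section \ref{sec:limit}. The example is constructed in Section \ref{sec:example}.

\section{The model and main results}\label{sec:model}

\subsection{Notation}
Throughout, $\Om\subset\R^3$ is a bounded Lipschitz domain, $I=[0,T]$ with arbitrary $T>0$, $p>3$, and $p'=p/(p-1)$. Material points are denoted by $X$ and spatial points by $x$. We write $\GL$ for the matrices with positive determinant. A colon denotes the scalar product of tensors of equal order. Target spaces are omitted from function spaces, and fields on $\Om$ are extended by zero when necessary. The constants $c,C>0$ may change between lines.

\subsection{Energies and stresses}
Fix a constant $C_0\ge p$.

\smallskip
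\noindent\textbf{Stored energy:} We assume that $W\colon\GL\to[1,\infty)$ satisfies:
\begin{enumerate}[label=(W.\arabic*)]
\item\label{W1} $W$ is $C^3$, and $W(QF)=W(F)$ for all $Q\in SO(3)$;
\item\label{W2} $W(F)/(|F|+\det F)\to\infty$ as $|F|\to\infty$;
\item\label{W3} $W(F)\ge C_0^{-1}(\det F)^{-s}$ for some $s>\frac1{p-1}$;
\item\label{W4} $|\partial_FW(F)F^T|\le C_0W(F)$.
\end{enumerate}
The spatial energy density and the elastic Cauchy stress are
\[
e(F)\defas\frac{W(F)}{\det F},\qquad \TT(F)\defas\frac{\partial_FW(F)F^T}{\det F}\in\Sym .
\]
Note that $e\ge c>0$ by \ref{W2}, and $|\TT|\le C_0e$ by \ref{W4}. Up to an additive constant, the assumptions hold for the polyconvex Ogden energies \cite{Ball77}
\[
W(F)=\sum_i a_i\tr (F^TF)^{\alpha_i/2}+\sum_j b_j\tr\big(\cof F^TF\big)^{\beta_j/2}+c_1(\det F)^{q}+c_2(\det F)^{-s},
\]
where $a_i,c_1,c_2>0$, $b_j\ge0$, $\alpha_i,q>1$, $\beta_j\ge1$, and $s\ge\frac12$. They remain true after any smooth frame-indifferent modification on a compact subset of $\GL$, so multiwell energies are allowed.

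\smallskip
\noindent\textbf{Viscous stress:} We assume that $\VS\colon\GL\times\Sym\to\Sym$ is continuous and satisfies:
\begin{enumerate}[label=(S.\arabic*)]
\item\label{S1} $\VS(QF,QDQ^T)=Q\,\VS(F,D)Q^T$ for all $Q\in SO(3)$;
\item\label{S2} $\VS(F,0)=0$ and $|\VS(F,D)|\le C_0(1+|D|)^{p-1}$;
\item\label{S3} $(\VS(F,D)-\VS(F,\bar D)):(D-\bar D)\ge C_0^{-1}(1+|D|+|\bar D|)^{p-2}|D-\bar D|^2$;
\item\label{S4} $|\VS(F,D)-\VS(\bar F,D)|\le C_K(1+|D|)^{p-1}|F-\bar F|$ for $F,\bar F$ in any compact set $K\subset\GL$.
\end{enumerate}
Conditions \ref{W1}--\ref{W4} and \ref{S1}--\ref{S4} are assumed in the whole paper.

\smallskip
\noindent\textbf{Forces:} We fix $m\in(p',\infty)$ and take $g\in L^m(I;W^{-1,m}(\Om))$. By Korn's inequality and duality, the divergence maps $L^m(I\times\Om;\Sym)$ onto this space. We therefore write $g=\diver G$ with $G\in L^m$ symmetric. By the open mapping theorem, a convergent sequence $g_n\to g$ can be represented by $G_n\to G$ in $L^m$.

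\smallskip
\noindent\textbf{Admissible deformations:} Let $\mathcal Y$ be the set of all $y\in W^{1,1}(\Om)$ with values in $\overline\Om$ such that $\det\nabla y>0$ a.e., $W(\nabla y)\in L^1(\Om)$, and
\begin{equation}\label{cov}
\int_\Om f(y)\det\nabla y\di X=\int_\Om f\di x\qquad\text{for all }f\in C(\overline\Om).
\end{equation}
By the area formula \cite{Hajlasz}, such a map is a bijection of $\Om$ after null sets are discarded, and both $y$ and $y^{-1}$ preserve null sets. In particular, matter does not interpenetrate. The spatial fields $F\defas\nabla y\circ y^{-1}$ and $\rho\defas1/\det F$ are defined almost everywhere. We write $\mathcal Y^{\rm reg}\subset\mathcal Y$ for the restrictions of orientation-preserving $C^2$-diffeomorphisms of $\R^3$ which map $\Om$ onto itself.

\subsection{The regularized system}
As in \cite{ABFS}, we use two regularizations. One is a higher-order viscosity with coefficient $\eps\ge0$. The other is a strain-gradient energy $\kappa\int_\Om H(\nabla^2y)\di X$ with $\kappa\ge0$, where
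\[
H(\nabla^2y)=|\nabla^2y|^a\quad\text{or}\quad H(\nabla^2y)=|\Delta y|^a,\qquad 1<a<p .
\]
Let $H_{i\alpha\beta}$ be the derivative of $H$ with respect to $\partial_{\alpha\beta}y_i$. With summation over repeated indices, we define the spatial fields
\[
e^\hy\defas\kappa\rho\,H\circ y^{-1},\qquad
\TT^\hy_{ij}\defas\kappa\rho\,(H_{i\alpha\beta}\,\partial_{\alpha\beta}y_j)\circ y^{-1},\qquad
\HH_{ijk}\defas\kappa\rho\,(H_{i\alpha\beta}\,\partial_\alpha y_j\,\partial_\beta y_k)\circ y^{-1}.
\]
The first variation of the strain-gradient energy in the direction $z\circ y$ is $\int_\Om\TT^\hy:\nabla z+\HH:\nabla^2z\di x$. The tensor $\TT^\hy$ is symmetric, and $|\TT^\hy|\le C_0e^\hy$. Only when $\kappa>0$, we additionally assume
\begin{equation}\label{W5}
\big(|F|^2(\det F)^{-1/p}\big)^{a_*}\le C_0W(F),\qquad a_*\defas\frac{ap}{p-a}.
\end{equation}
The existence theorem below uses $\kappa=0$ and does not need \eqref{W5}.

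\begin{definition}[Regular solutions]\label{def:reg}
Let $\eps,\kappa\ge0$, $y_0\in\mathcal Y^{\rm reg}$, and $v_0\in L^2(\Om)$. A pair $(y,u)$ is a \emph{regular solution} with data $(y_0,v_0,g)$ if
\[
u\in L^\infty(I;L^2(\Om))\cap L^p(I;W^{1,p}_0(\Om))\cap L^2(I;H^4_0(\Om)),
\]
if $\partial_ty=u\circ y$, $y(0)=y_0$, and $u(0)\circ y_0=v_0$, and if for all $z\in H^4_0(\Om)$
\begin{equation}\label{regeq}
\frac{\di}{\di t}\int_\Om\rho u\cdot z\di x+\int_\Om(\sigma-\rho u\otimes u):\nabla z+\HH:\nabla^2z+\eps\nabla^4u:\nabla^4z\di x=0,
\end{equation}
where $\sigma\defas\TT(F)+\TT^\hy+\VS(F,\sD u)+G$.
\end{definition}

Since $H^4\subset C^2$, we have $y(t)\in\mathcal Y^{\rm reg}$ for all $t$. Lemma \ref{lem:kinetic} shows that $u\in C(I;L^2(\Om))$. For $\eps=\kappa=0$, a regular solution is an exact solution of \eqref{system}.

\subsection{The system without regularization}

\begin{definition}[Generalized solutions]\label{def:gen}
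Let $y_0\in\mathcal Y$ and $v_0\in L^2(\Om)$. A pair
\[
y\in C(I;W^{1,1}(\Om))\cap W^{1,\infty}(I;L^2(\Om)),\qquad u\in L^p(I;W^{1,p}_0(\Om))
\]
is a \emph{generalized solution} of \eqref{system} with data $(y_0,v_0,g)$ if the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{D1} We have $y(0)=y_0$, and $y(t)\in\mathcal Y$ and $y(t)=y_0$ on $\partial\Om$ for all $t$. For a.e.\ $X$, the curves $t\mapsto y(t,X)$ and $t\mapsto\nabla y(t,X)\in\GL$ are absolutely continuous, with $\partial_ty=u\circ y$ and $\partial_t\nabla y=(\nabla u\circ y)\nabla y$.
\item\label{D2} There are bounded, weakly* measurable families of measures $\mu_t\ge0$ and $\RR_t$ on $\Om$, the latter with values in $\Sym$, such that for a.e.\ $t$
\[
|\RR_t|\le C_0\,\mu_t\qquad\text{and}\qquad\mu_t\text{ is singular with respect to Lebesgue measure.}
\]
\item\label{D3} With $\Sigma\defas\TT(F)+\VS(F,\sD u)+\RR$, we have
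\[
\partial_t(\rho u)+\diver(\rho u\otimes u)=\diver\Sigma+g
\]
in distributions on $[0,T)\times\Om$, with the initial momentum determined by $(y_0,v_0)$.
\item\label{D4} Let $\mathcal E\defas\frac12\rho|u|^2+e(F)+\mu$. There is a measure $\mathfrak d\ge0$ on $(0,T)\times\Om$, singular with respect to Lebesgue measure, such that
\begin{equation}\label{locen}
\partial_t\mathcal E+\diver(\mathcal Eu-\Sigma u)+\VS(F,\sD u):\sD u+\mathfrak d=g\cdot u
\end{equation}
in distributions. Moreover, for a.e.\ $t$,
\begin{equation}\label{globen}
\mathcal E_t(\Om)+\int_0^t\!\!\int_\Om\VS(F,\sD u):\sD u\di x\di t'\le\int_\Om\tfrac12|v_0|^2+W(\nabla y_0)\di X+\int_0^t\langle g,u\rangle\di t'.
\end{equation}
\end{enumerate}
We speak of a \emph{weak solution} if \ref{D3} holds with $\RR=0$.
\end{definition}

\begin{theorem}[Propagation of compactness]\label{thm:compact}
Let $(y_n,u_n)$ be regular solutions with parameters $\eps_n,\kappa_n\ge0$ tending to zero and with data $(y_{0,n},v_{0,n},g_n)$. Suppose that $y_0\in\mathcal Y$ and
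\begin{equation}\label{data}
\begin{gathered}
y_{0,n}\to y_0\ \text{ in }W^{1,1}(\Om),\qquad W(\nabla y_{0,n})\to W(\nabla y_0)\ \text{ and }\ \kappa_nH(\nabla^2y_{0,n})\to0\ \text{ in }L^1(\Om),\\
v_{0,n}\to v_0\ \text{ in }L^2(\Om),\qquad g_n\to g\ \text{ in }L^m(I;W^{-1,m}(\Om)).
\end{gathered}
\end{equation}
Then there is a generalized solution $(y,u)$ with data $(y_0,v_0,g)$ such that, along a subsequence,
\[
y_n(t)\to y(t)\ \text{ strongly in }W^{1,1}(\Om)\text{ for every }t\in I,\qquad
\nabla u_n\to\nabla u\ \text{ strongly in }L^q(I\times\Om)\text{ for }q<p.
\]
The measures $\mu$ and $\RR$ are the weak* limits of $e(F_n)+e_n^\hy-e(F)$ and $\TT(F_n)+\TT_n^\hy-\TT(F)$.
\end{theorem}

No relation between $\eps_n$ and $\kappa_n$ is required. If the stored energies converge to $\int_\Om W(\nabla y(t))\di X$ for a.e.\ $t$, then $\mu=0$ and the limit is a weak solution.

We call $(\bar u,\bar F)$ a \emph{strong solution} if $\bar u$ and $\bar F$ are $C^1$ on $I\times\overline\Om$, $\det\bar F>0$, $\bar u=0$ on $\partial\Om$, $\partial_t\bar F+(\bar u\cdot\nabla)\bar F=\nabla\bar u\,\bar F$, and the second equation in \eqref{system} holds in distributions.

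\begin{theorem}[Existence and weak--strong uniqueness]\label{thm:exist}
Let $y_0\in\mathcal Y^{\rm reg}$. More generally, let $y_0\in\mathcal Y$ be a $W^{1,1}$-limit of maps $y_{0,n}\in\mathcal Y^{\rm reg}$ with $W(\nabla y_{0,n})\to W(\nabla y_0)$ in $L^1$. Then a generalized solution on $I$ exists for every $v_0\in L^2(\Om)$ and every $g\in L^m(I;W^{-1,m}(\Om))$.

If a strong solution with the same data exists on $[0,T_*]\subset I$, then every generalized solution coincides with it on $[0,T_*]$, and $\mu$ and $\RR$ vanish there.
\end{theorem}

\begin{theorem}[Formation of a singular stress]\label{thm:example}
Let $0\in\Om$, $m\in(p',\frac32)$, and
\[
W(F)=\tfrac12|F|^2+(\det F)^2+3(\det F)^{-1},\qquad \VS(F,D)=(1+|D|^2)^{\frac{p-2}2}D .
\]
There are smooth solutions of \eqref{system} whose data satisfy \eqref{data} with $y_0(X)=X$ and $v_0=0$, and whose limit has the following property. For a.e.\ $t>0$, the measure $\RR_t$ is supported on a line segment and $\diver\RR_t\ne0$. In particular, the limit is not a weak solution.
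\end{theorem}

\section{The regularized system}\label{sec:reg}

\subsection{Energy balance and existence}
For a regular solution we write $D_t\defas\partial_t+u\cdot\nabla$. Differentiating $\partial_ty=u\circ y$ with respect to $X$ gives
\begin{equation}\label{transport}
\begin{gathered}
D_tF=\nabla u\,F,\qquad\partial_t\rho+\diver(\rho u)=0,\qquad
\partial_te(F)+\diver(e(F)u)=\TT(F):\nabla u,\\
\partial_te^\hy+\diver(e^\hy u)=\TT^\hy:\nabla u+\HH:\nabla^2u .
\end{gathered}
\end{equation}
Together with Lemma \ref{lem:kinetic} for $\phi=1$ and $b=0$, this yields
\begin{equation}\label{energy}
\Big[\int_\Om\tfrac12\rho|u|^2+e(F)+e^\hy\di x\Big]_0^t+\int_0^t\!\!\int_\Om\big(\VS(F,\sD u)+G\big):\sD u+\eps|\nabla^4u|^2\di x\di t'=0 .
\end{equation}
The following construction is standard; compare \cite{Roubicek}.

\begin{proposition}[Existence of regular solutions]\label{prop:reg}
If $\eps>0$, a regular solution exists for all data in Definition \ref{def:reg}.
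\end{proposition}

\begin{proof}
Choose increasing finite-dimensional spaces $V_N\subset C_c^\infty(\Om)$ whose union is dense in $H^4_0(\Om)$. A field $\hat u\in C([0,T_*];V_N)$ determines $y$, $F$, and $\rho$ through its flow. Integrate \eqref{regeq} in time for $z\in V_N$, and evaluate all terms except $\int\rho(t)u(t)\cdot z\di x$ at $\hat u$. This defines $u\in C([0,T_*];V_N)$. The map $\hat u\mapsto u$ is continuous and compact, and it preserves a ball if $T_*$ is small. Schauder's theorem gives a local Galerkin solution $u_N$. Testing with $u_N$ shows \eqref{energy}, so $u_N$ extends to $I$ and is bounded in the spaces of Definition \ref{def:reg}.

In particular, $u_N$ is bounded in $L^2(I;C^2)$. Hence $\rho_N$ and $1/\rho_N$ are bounded in $L^\infty(I;W^{1,\infty})\cap H^1(I;L^\infty)$, and they converge uniformly along a subsequence. By the equation, $\int\rho_Nu_N\cdot z\di x$ is equicontinuous in time for each $z\in\bigcup_NV_N$. Thus, along a further subsequence, $u_N(t)\weakly u(t)$ in $L^2$ for all $t$. Since $H^4$ embeds compactly into $C^2$, Ehrling's lemma gives $u_N\to u$ in $L^2(I;C^2)$. Therefore $y_N\to y$ in $C(I;C^2)$, and we can pass to the limit in every term of \eqref{regeq}.
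\end{proof}

\subsection{A priori bounds and convergence of the velocity}
From now until the end of the proof of Theorem \ref{thm:compact}, $(y_n,u_n)$ is a sequence as in that theorem. We write $J_n\defas\det\nabla y_n$ and $\VS_n\defas\VS(F_n,\sD u_n)$. By \eqref{energy}, \ref{S2}, \ref{S3}, and Korn's inequality,
\begin{equation}\label{bounds}
\sup_{t\in I}\int_\Om\rho_n|u_n|^2+e(F_n)+e_n^\hy\di x+\int_I\!\int_\Om|\nabla u_n|^p+|\VS_n|^{p'}+\eps_n|\nabla^4u_n|^2\di x\di t\le C .
\end{equation}
By \ref{W2}, the functions $\nabla y_n(t)$ and $J_n(t)$ are equi-integrable, uniformly in $n$ and $t$. By \ref{W3}, $\rho_n$ is bounded in $L^\infty(I;L^{1+s})$. Furthermore,
\begin{equation}\label{small}
\sqrt{\eps_n}\,\|u_n\|_{L^2(I;H^3)}\to0,\qquad\|\HH_n\|_{L^\infty(I;L^{p'})}\to0 .
\end{equation}
The first limit follows by interpolation between $L^2$ and $H^4$. For the second, we change variables and use $\frac1{p'}=(1-\frac1a)+\frac1{a_*}$ and \eqref{W5}:
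\[
\|\HH_n(t)\|_{L^{p'}}\le C\kappa_n\big\|H(\nabla^2y_n)^{1-\frac1a}|\nabla y_n|^2J_n^{-1/p}\big\|_{L^{p'}}
\le C\kappa_n^{1/a}\big\||\nabla y_n|^2J_n^{-1/p}\big\|_{L^{a_*}}\le C\kappa_n^{1/a}.
\]

\begin{lemma}[First compactness properties]\label{lem:first}
There are $y$, $u$, and $\rho$ such that, along a subsequence:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item\label{Fa} For a.e.\ $X$, $y_n(\cdot,X)\to y(\cdot,X)$ uniformly on $I$.
\item\label{Fb} For every $t$, $\rho_n(t)\weakly\rho(t)$ in $L^{1+s}(\Om)$, the image of $\di X$ under $y(t)$ is $\rho(t)\di x$, and $\rho(t)>0$ a.e.
\item\label{Fc} $u_n\weakly u$ in $L^p(I;W_0^{1,p}(\Om))$ and $u_n\to u$ in $L^p(I;C(\overline\Om))$. Moreover, $\partial_ty=u\circ y$.
\item\label{Fd} There is a function $\omega$ on $\Om$, positive a.e., such that for all Borel functions $f\ge0$
\[
\int_\Om\omega(X)\int_If(t,y(t,X))\di t\di X\le\int_I\!\int_\Om f\di x\di t .
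\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1 (Deformation and density):}
The maps $y_n$ are bounded in $L^\infty\cap W^{1,1}(I\times\Om)$, so a subsequence converges in $L^2(I\times\Om)$. As $\partial_ty_n$ is bounded in $L^\infty(I;L^2)$, interpolation in time gives convergence in $L^2(\Om;C(I))$. This proves \ref{Fa}. Since $\rho_n(t)\di x$ is the image of $\di X$ under $y_n(t)$, the first two claims in \ref{Fb} follow. Next,
\[
|\{\rho_n(t)<\theta\}|=\int_{\{J_n(t)>1/\theta\}}J_n(t)\di X\to0\qquad\text{as }\theta\to0,
\]
uniformly in $n$ and $t$. Hence $\int_E\rho_n(t)\di x$ has a positive lower bound which depends only on $|E|>0$. In particular, $\rho(t)>0$ a.e.

\textit{Step 2 (Velocity):}
The weak convergence in \ref{Fc} follows from \eqref{bounds}. As $p>3$, the space $L^1$ embeds compactly into $W^{-1,p'}$. Thus $\rho_n(t)\to\rho(t)$ boundedly in $W^{-1,p'}$, and so $\rho_nu_n\to\rho u$ in distributions. The momenta $\rho_nu_n$ are bounded in $L^\infty(I;L^1)$, and by \eqref{regeq} their time derivatives are bounded in $L^{p'}(I;H^{-4})$. Therefore $\rho_nu_n\to\rho u$ in $C(I;W^{-1,p'})$. Expanding the square, we find that
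\[
k_n(t)\defas\|\sqrt{\rho_n}\,(u_n-u)(t)\|_{L^2}
\]
tends to zero in $L^2(I)$. Since $k_n(t)\le C(1+\|u(t)\|_{L^\infty})$, it also tends to zero in $L^p(I)$. By Step 1, each ball of radius $r$ centered in $\overline\Om$ has $\rho_n(t)$-mass at least $c(r)>0$. Morrey's inequality therefore gives
\[
\|(u_n-u)(t)\|_{L^\infty}\le Cr^{1-3/p}\|\nabla(u_n-u)(t)\|_{L^p}+c(r)^{-1/2}k_n(t).
\]
Letting $n\to\infty$ and then $r\to0$ proves the strong convergence. We can now pass to the limit in $\partial_ty_n=u_n\circ y_n$.

\textit{Step 3 (Proof of \ref{Fd}):}
By \ref{W3}, the number $\gamma\defas s/p'-1/p$ lies in $(0,s)$. Since $\partial_tJ_n=J_n(\diver u_n)\circ y_n$, Young's inequality gives
\[
|\partial_tJ_n^{-\gamma}|\le C\big(J_n|(\diver u_n)\circ y_n|^p+J_n^{-s}\big).
\]
The right-hand side is bounded in $L^1(I\times\Om)$. Hence $\omega_n(X)\defas\min\{1,\min_tJ_n(t,X)\}$ satisfies $\int_\Om\omega_n^{-\gamma}\di X\le C$. By convexity, a weak* limit $\omega$ satisfies the same bound, so it is positive a.e. For continuous $f\ge0$, a change of variables shows the inequality in \ref{Fd} for $(\omega_n,y_n)$. It passes to the limit by \ref{Fa}. Being an inequality between measures, it extends to Borel functions.
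\end{proof}

\section{Relative energy along particle paths}\label{sec:tube}

\subsection{The relative energy density}
For two matrices $F$ and $\bar F$ we write
\[
\beta=\beta(F,\bar F)\defas\min\{|F-\bar F|^2,1\}.
\]

\begin{lemma}[Relative energy density]\label{lem:psi}
Let $\mathcal C\subset\GL$ be compact. There is a $C^1$-function $\Psi(F,\bar F)$ with the following properties for $F\in\GL$ and $\bar F\in\mathcal C$. The function $\Psi-W(F)$ and its first derivatives are bounded, and its $F$-derivative vanishes for $F$ outside a compact subset of $\GL$. The quantities
\[
h\defas\frac{\Psi}{\det F},\qquad\Theta\defas\partial_F\Psi\,F^T+\partial_{\bar F}\Psi\,\bar F^T,\qquad
\mathcal N\defas\frac{\partial_F\Psi\,F^T}{\det F}-\TT(F)+\TT(\bar F)
\]
satisfy
\begin{gather}
cW(F)\beta\le\Psi\le CW(F)\beta,\qquad|\Theta|\le C\Psi,\qquad|\mathcal N|+|\partial_{\bar F}\Psi|\le C\sqrt\beta,\label{psi1}\\
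\beta\le Ch,\qquad|e(F)-e(\bar F)|+|\TT(F)-\TT(\bar F)|\le C(\sqrt h+h).\label{psi2}
\end{gather}
Moreover, for all $D,\bar D\in\Sym$,
\begin{equation}\label{psi3}
\big(\VS(F,D)-\VS(\bar F,\bar D)\big):(D-\bar D)\ge c\big(|D-\bar D|^2+|D-\bar D|^p\big)-C(1+|\bar D|^p)h .
\end{equation}
The constants depend on $\mathcal C$.
\end{lemma}

\begin{proof}
Choose $\varrho\in(0,1)$ such that the closed $2\varrho$-neighborhood of $\mathcal C$ lies in $\GL$. Let $0\le\vartheta\le1$ be smooth, with $\vartheta(Z)=1$ for $|Z|\le\varrho$ and $\vartheta(Z)=0$ for $|Z|\ge2\varrho$. With $Z\defas F-\bar F$ and a large constant $\lambda$, set
\[
\Psi(F,\bar F)\defas W(F)-W(\bar F)-\vartheta(Z)\,\partial_FW(\bar F):Z+\lambda\big(\vartheta(Z)|Z|^2+1-\vartheta(Z)\big).
\]
The claims on $\Psi-W$ are clear.

Suppose that $|Z|\le\varrho$. By Taylor's formula, $\Psi=\mathbb Q(F,\bar F)[Z,Z]$, where the quadratic form $\mathbb Q$ is $C^1$ in $(F,\bar F)$. It is uniformly positive definite if $\lambda$ is large. For any matrix $L$, the number $\Theta:L$ is the derivative of $\Psi(\exp(\tau L)F,\exp(\tau L)\bar F)$ at $\tau=0$. Along this curve $Z$ becomes $\exp(\tau L)Z$, so $|\Theta|\le C|Z|^2$. The other bounds in \eqref{psi1} and \eqref{psi2} follow from local Lipschitz continuity.

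Suppose that $|Z|\ge\varrho$. Then $\beta\ge\varrho^2$, and $W(F)\le\Psi\le CW(F)$ if $\lambda$ is large. The quantities $\mathcal N$ and $\partial_{\bar F}\Psi$ are bounded, and $|\Theta|\le CW(F)$ by \ref{W4}. Since $h\ge e(F)\ge c$, we also get \eqref{psi2}.

Finally, \ref{S2} and \ref{S4} give $|\VS(F,\bar D)-\VS(\bar F,\bar D)|\le C(1+|\bar D|)^{p-1}\sqrt\beta$. Combining this with \ref{S3} and Young's inequality proves \eqref{psi3}.
\end{proof}

\subsection{Good material points}
For $X\in\Om$ we set
\[
\xi(t)\defas y(t,X),\qquad L(t)\defas\nabla u(t,\xi(t)),\qquad\bar G(t)\defas G(t,\xi(t)),\qquad\ell(t,x)\defas\dot\xi(t)+L(t)(x-\xi(t)).
\]
Let $F_0$, $\rho_0$, and $u_0\defas v_0\circ y_0^{-1}$ be the spatial fields of the initial data.

\begin{lemma}[Good points]\label{lem:good}
Almost every $X\in\Om$ has the following properties.
\begin{enumerate}[label=\textup{(G.\arabic*)},leftmargin=*]
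\item\label{G1} The path $\xi(I)$ is a compact subset of $\Om$, $L\in L^p(I)$, and $\bar G\in L^{p'}(I)$.
\item\label{G2} As $r\to0$,
\[
\int_I\Big(\frac1r\sup_{B_r(\xi(t))}|u-\ell|\Big)^p\di t+\int_I\fint_{B_r(\xi(t))}|G-\bar G|^{p'}\di x\di t\to0 .
\]
\item\label{G3} With $x_0\defas y_0(X)$, we have $F_0(x_0)=\nabla y_0(X)\in\GL$, and as $r\to0$,
\[
\fint_{B_r(x_0)}\rho_0|u_0-u_0(x_0)|^2+e(F_0)\,\beta(F_0,F_0(x_0))\di x\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:first}\ref{Fd}, an integrable function on $I\times\Om$ is integrable in time along a.e.\ path. Likewise, a null subset of $I\times\Om$ meets a.e.\ path in a null set of times.

Let $M$ be the spatial maximal operator, and fix $\tilde p\in(3,p)$. Morrey's inequality gives
\[
\Lambda(t,x)\defas\sup_{x'\ne x}\frac{|u(t,x')-u(t,x)|}{|x'-x|}\le C\big(M|\nabla u|^{\tilde p}\big)^{1/\tilde p}(t,x).
\]
Hence $\Lambda\in L^p(I\times\Om)$. Since $m>p'$, the function $M|G|^{p'}$ is integrable as well. For a.e.\ $(t,x)$, the map $u(t,\cdot)$ is classically differentiable at $x$, and $x$ is an $L^{p'}$-Lebesgue point of $G(t,\cdot)$. Dominated convergence along a.e.\ path now gives \ref{G2} and the integrability in \ref{G1}. Since $u$ vanishes on $\partial\Om$, we have $|\dot\xi|\le\Lambda(t,\xi)\dist(\xi,\partial\Om)$. By Gronwall's lemma, $\xi$ stays away from the boundary.

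Property \ref{G3} holds whenever $x_0$ is a point of approximate continuity of $F_0$ and a Lebesgue point of $e(F_0)$, $\rho_0$, $\rho_0u_0$, and $\rho_0|u_0|^2$. This is the case for a.e.\ $X$, because $y_0\in\mathcal Y$.
\end{proof}

\subsection{Decay in thin tubes}
Fix a point $X$ as in Lemma \ref{lem:good}; we call such points \emph{good}. In this subsection, constants may depend on $X$, but not on $n$ or $r$. Let $\bar F=\bar F(\cdot,X)\in W^{1,p}(I;\GL)$ solve
\begin{equation}\label{Fbar}
\dot{\bar F}=L\bar F,\qquad\bar F(0)=\nabla y_0(X).
\end{equation}
We apply Lemma \ref{lem:psi} with $\mathcal C=\bar F(I)$ and put
\[
w_n\defas u_n-\ell,\qquad h_n\defas\rho_n\Psi(F_n,\bar F)+e_n^\hy,\qquad E_r(t)\defas\xi(t)+\bar F(t)B_r(0).
\]
The ellipsoids $E_r(t)$ are transported by $\ell$, and $B_{cr}(\xi(t))\subset E_r(t)\subset B_{Cr}(\xi(t))$. We only consider $r\le1$ so small that they stay in a compact subset of $\Om$. Define
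\[
A_n(r)\defas\frac1{r^3}\Big(\sup_{t\in I}\int_{E_r(t)}h_n\di x+\int_I\!\int_{E_r(t)}|\sD w_n|^p+\eps_n|\nabla^4u_n|^2\di x\di t\Big),\qquad A(r)\defas\limsup_{n\to\infty}A_n(r).
\]
The energy bound \eqref{bounds} gives only $A(r)\le Cr^{-3}$.

\begin{proposition}[Decay of the relative energy]\label{prop:decay}
At every good point, $A(r)\to0$ as $r\to0$.
\end{proposition}

\begin{proof}
We write $o(1)$ for nonnegative quantities, independent of $t$, which tend to zero when we first take $\limsup_{n\to\infty}$ and then let $r\to0$. We write ${\rm Err}$ for any quantity whose absolute value is at most $o(1)\,r^3(1+A_n(r))$. Integrals with respect to $x$ are over $E_r=E_r(t)$.

Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Set
\[
\zeta(t,x)\defas\chi\big(r^{-1}\bar F(t)^{-1}(x-\xi(t))\big),\qquad\phi\defas\zeta^2 .
\]
By \eqref{Fbar}, $\partial_t\phi+\ell\cdot\nabla\phi=0$. With $D_t=\partial_t+u_n\cdot\nabla$, this means that $D_t\phi=w_n\cdot\nabla\phi$.

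\textit{Step 1 (Flux terms):}
Extend $L$ by zero, and let $L_r$ be its mollification in time at scale $r$. Then $L_r\to L$ in $L^p(I)$, $r\|\dot L_r\|_{L^p}\le C$, and $|L_r|\le Cr^{-1/p}$. Define
\[
\delta(t)\defas\frac1r\sup_{E_r(t)}|w_n|+|L(t)-L_r(t)| .
\]
By \ref{G2} and Lemma \ref{lem:first}\ref{Fc}, and since $G_n\to G$ in $L^m$,
\begin{equation}\label{delta}
\|\delta\|_{L^p(I)}=o(1),\qquad\int_I\!\int|G_n-\bar G|^{p'}\di x\di t=o(1)\,r^3 .
\end{equation}
Let $\bar\VS\defas\VS(\bar F,\sD\ell)$ and $\bar\sigma\defas\TT(\bar F)+\bar\VS+\bar G$. These depend only on time. By \eqref{psi2} and \ref{S2},
\[
\rho_n\le e(F_n)\le C(1+h_n),\qquad
|\sigma_n|+|\bar\sigma|\le C\big(1+h_n+|L|^{p-1}+|\sD w_n|^{p-1}+|\bar G|+|G_n-\bar G|\big).
\]
H\"older's inequality and \eqref{delta} therefore give
\begin{equation}\label{flux}
\sup_{t\in I}\int\rho_n\di x\le Cr^3(1+A_n(r)),\qquad
\int_I\delta\int\big(|\sigma_n|+|\bar\sigma|+h_n+\delta\big)\di x\di t={\rm Err}.
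\end{equation}

\textit{Step 2 (Power of the stress):}
We claim that, for all $t\in I$,
\begin{equation}\label{power}
\int_0^t\!\!\int\phi\big(\sigma_n:\nabla w_n+\HH_n:\nabla^2u_n+\eps_n|\nabla^4u_n|^2\big)\di x\di t'\le{\rm Err}.
\end{equation}
The field $\ell$ need not be differentiable in time. We replace it by $b(t,x)\defas b_n(t)+L_r(t)(x-\xi(t))$, where $b_n(t)\in\R^3$ is chosen such that $z\defas u_n-b$ satisfies
\begin{equation}\label{mean}
\int\rho_n\phi\,z\di x=0 .
\end{equation}
The function $b_n$ is absolutely continuous by \eqref{regeq} and \eqref{transport}. The field $z$ is obtained from $w_n+(L-L_r)(x-\xi)$ by subtracting its mean with respect to $\rho_n\phi\di x$. Hence, on $E_r$,
\begin{equation}\label{zbounds}
|z|\le Cr\delta,\qquad|\nabla(\phi z)-\phi\nabla w_n|+|D_t\phi|\le C\delta,\qquad|u_n-\dot\xi|\le Cr(|L|+\delta).
\end{equation}
We apply Lemma \ref{lem:kinetic} with this choice of $\phi$ and $b$, and we estimate the terms in \eqref{kinetic}.

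We have $D_tb=\dot b_n+\dot L_r(x-\xi)+L_r(u_n-\dot\xi)$. The contribution of $\dot b_n$ vanishes by \eqref{mean}. By \eqref{zbounds}, the right-hand side of \eqref{kinetic} is thus bounded by
\[
Cr\Big(\sup_{t\in I}\int\rho_n\di x\Big)\int_I\delta\big(r\delta^2+r|\dot L_r|+r|L_r|(|L|+\delta)\big)\di t .
\]
Since $p>3$, the time integral is at most $C(1+\|\delta\|_{L^p})^3$. So this term is ${\rm Err}$.

The kinetic term at time $t$ is nonnegative. Subtracting the mean decreases the $L^2(\rho_n\phi)$-norm, so at time zero
\[
\int\rho_n\phi|z|^2\di x\le2\int\rho_n\phi\,|u_n-u_0(x_0)|^2\di x+Cr^{2-2/p}\int\rho_n\di x .
\]
In material coordinates, \eqref{data} shows that the first integral on the right converges to $\int\rho_0\phi|u_0-u_0(x_0)|^2\di x$. By \ref{G3} and \eqref{flux}, the right-hand side is ${\rm Err}$.

By \eqref{zbounds} and \eqref{flux}, replacing $\sigma_n:\nabla(\phi z)$ by $\phi\,\sigma_n:\nabla w_n$ costs ${\rm Err}$. Finally, $b$ is affine in $x$. For $k=2,4$, the difference $\nabla^k(\phi z)-\phi\nabla^ku_n$ therefore contains only derivatives of $z$ of order below $k$. For fixed $r$, the coefficients of $b$ are bounded in $L^p(I)$. By \eqref{bounds} and \eqref{small}, the corresponding terms tend to zero as $n\to\infty$. This proves \eqref{power}.

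\textit{Step 3 (Relative energy inequality):}
We use \eqref{transport}, \eqref{Fbar}, and $\nabla u_n=\nabla w_n+L$. With $\mathcal N$ and $\Theta$ evaluated at $(F_n,\bar F)$, we obtain
\[
\partial_th_n+\diver(h_nu_n)=\big(\TT(F_n)+\TT_n^\hy-\TT(\bar F)+\mathcal N\big):\nabla w_n+\HH_n:\nabla^2u_n+(\rho_n\Theta+\TT_n^\hy):L .
\]
The last term is bounded by $C|L|h_n$. In the first term we substitute
\[
\TT(F_n)+\TT_n^\hy-\TT(\bar F)=\sigma_n-\bar\sigma-(\VS_n-\bar\VS)-(G_n-\bar G).
\]
We then multiply by $\phi$ and integrate over $(0,t)$ and over space. The terms $\int h_nD_t\phi\di x$ and
\[
\int\phi\,\bar\sigma:\nabla w_n\di x=-\int\bar\sigma:(w_n\otimes\nabla\phi)\di x
\]
contribute ${\rm Err}$ by \eqref{flux}. By \eqref{data}, the initial value $\int\phi h_n\di x$ converges to $\int\phi\rho_0\Psi(F_0,F_0(x_0))\di x$. It is ${\rm Err}$ by \eqref{psi1} and \ref{G3}. Using \eqref{power}, \eqref{psi3}, and $|\mathcal N|\le C\sqrt{h_n}$, we arrive at
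\begin{align*}
&\int\phi h_n(t)\di x+c\int_0^t\!\!\int\phi\big(|\sD w_n|^2+|\sD w_n|^p+\eps_n|\nabla^4u_n|^2\big)\di x\di t'\\
&\qquad\le C\int_0^t\!\!\int\phi\Big((1+|L|^p)h_n+\sqrt{h_n}\,|\nabla w_n|+|G_n-\bar G||\sD w_n|\Big)\di x\di t'+{\rm Err}.
\end{align*}
Korn's inequality for the compactly supported field $\zeta w_n$ gives
\[
\int\phi|\nabla w_n|^2\di x\le8\int\phi|\sD w_n|^2\di x+Cr^3\delta^2 .
\]
We apply Young's inequality to the second and third terms on the right, absorb the powers of $\sD w_n$, and use \eqref{delta}. Since $1+|L|^p\in L^1(I)$, Gronwall's lemma bounds the left-hand side by ${\rm Err}$ for all $t$. As $\phi=1$ on $E_{r/2}$, we conclude that $A_n(r/2)\le o(1)(1+A_n(r))$. Letting $n\to\infty$ gives \eqref{idea}.

\textit{Step 4 (Iteration):}
Choose $r_1$ such that $\eta\le\frac12$ on $(0,r_1]$. Choose $K\ge1$ such that $A\le K$ on $[r_1/2,r_1]$. By \eqref{idea} and induction over dyadic intervals, $A\le K$ on $(0,r_1]$. One more application of \eqref{idea} gives $A(r/2)\le(1+K)\eta(r)\to0$.
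\end{proof}

\section{Vanishing regularization: Proofs of Theorems \ref{thm:compact} and \ref{thm:exist}}\label{sec:limit}

\subsection{Absence of oscillations and of diffuse concentrations}

\begin{lemma}[Strong convergence]\label{lem:strong}
For every $t\in I$, we have $y_n(t)\to y(t)$ in $W^{1,1}(\Om)$ and $\nabla y(t,X)=\bar F(t,X)$ for a.e.\ $X$. Moreover, $y(t)\in\mathcal Y$, $F_n(t)\to F(t)$ in measure, and $\rho(t)=1/\det F(t)$.
\end{lemma}

\begin{proof}
Fix $t$. Any subsequence of $F_n(t)$ has a further subsequence which generates a Young measure $(\nu_x)$ on the one-point compactification of $\R^{3\times3}$. Almost every $x$ is a Lebesgue point of $x\mapsto\langle\nu_x,\psi\rangle$ for all continuous $\psi$ simultaneously. By Lemma \ref{lem:first}\ref{Fb}, the point $x=y(t,X)$ has this property for a.e.\ good $X$. For $\psi=\beta(\cdot,\bar F(t,X))$, Proposition \ref{prop:decay} and \eqref{psi2} give
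\[
\langle\nu_x,\psi\rangle=\lim_{r\to0}\lim_{n\to\infty}\fint_{E_r(t)}\beta(F_n,\bar F)\di x=0 .
\]
Thus $\nu_{y(t,X)}$ is the Dirac mass at $\bar F(t,X)$. Since $\rho(t)>0$ a.e., a Borel set whose preimage under $y(t)$ is null is itself null. Hence $\nu_x$ is the Dirac mass at some $F_*(x)\in\GL$ for a.e.\ $x$. So $F_n(t)\to F_*$ in measure, and $F_*\circ y(t)=\bar F(t,\cdot)$.

The densities $\rho_n(t)$ are equi-integrable, and $y_n(t)\to y(t)$ a.e. By Lusin's theorem applied to $F_*$, the functions $\nabla y_n(t)=F_n(t)\circ y_n(t)$ converge in measure to $\bar F(t,\cdot)$. By equi-integrability, $\nabla y_n(t)$ and $J_n(t)$ converge in $L^1$. Thus $\nabla y(t)=\bar F(t,\cdot)$, and \eqref{cov} passes to the limit. Fatou's lemma now shows $y(t)\in\mathcal Y$, and $F_*=F(t)$. The limits do not depend on the subsequences chosen in this proof. Finally, $\rho_n(t)\to1/\det F(t)$ in measure, which identifies $\rho(t)$.
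\end{proof}

The functions
\[
f_n\defas|e(F_n)-e(F)|+|\TT(F_n)-\TT(F)|+e_n^\hy+|\sD u_n-\sD u|^p+\eps_n|\nabla^4u_n|^2
\]
are bounded in $L^1((0,T)\times\Om)$. Along a subsequence, they converge weakly* to a finite measure $\mathfrak m\ge0$.

\begin{lemma}[Concentrations are singular]\label{lem:singular}
The measure $\mathfrak m$ is singular with respect to Lebesgue measure, and $\sD u_n\to\sD u$ in measure.
\end{lemma}

\begin{proof}
Let $X$ be good, and let $Q_r\defas\{(t,x):0<t<T,\ x\in E_r(t)\}$. This is an open set. Define $\bar f_n$ like $f_n$, but with $\bar F$ and $\sD\ell$ in place of $F$ and $\sD u$. By Fatou's lemma and weak lower semicontinuity,
\[
\int_{Q_r}|e(F)-e(\bar F)|+|\TT(F)-\TT(\bar F)|+|\sD u-\sD\ell|^p\di x\di t\le\liminf_{n\to\infty}\int_{Q_r}\bar f_n\di x\di t .
\]
The triangle inequality and \eqref{psi2} then give
\[
\mathfrak m(Q_r)\le C\limsup_{n\to\infty}\int_{Q_r}\bar f_n\di x\di t\le Cr^3\big(\sqrt{A(r)}+A(r)\big).
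\]
Let $f$ be the density of the absolutely continuous part of $\mathfrak m$. For a.e.\ $X$, the point $y(t,X)$ is a Lebesgue point of $f(t,\cdot)$ for a.e.\ $t$. By Fatou's lemma and Proposition \ref{prop:decay},
\[
\int_If(t,y(t,X))\di t\le C\liminf_{r\to0}r^{-3}\mathfrak m(Q_r)=0 .
\]
Integration over $X$ gives $\int_I\int_\Om f\rho\di x\di t=0$, so $f=0$ a.e. Consequently, there are compact sets $K$ with $\mathfrak m(K)=0$ whose complements have arbitrarily small Lebesgue measure. On each of them, $f_n\to0$ in $L^1(K)$. Thus $f_n\to0$ in measure.
\end{proof}

\subsection{The balance laws}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
The asserted convergences follow from Lemmas \ref{lem:strong} and \ref{lem:singular}, \eqref{bounds}, and Korn's inequality. Property \ref{D1} follows from Lemmas \ref{lem:first} and \ref{lem:strong} and from \eqref{Fbar}. The curves $\bar F(\cdot,X)$ are continuous and the functions $\nabla y(t)$ are equi-integrable, so $y\in C(I;W^{1,1})$. The bound on $\partial_ty$ is inherited from \eqref{bounds}.

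Along a subsequence, define $\mu$ and $\RR$ as in the statement, as weak* limits in the dual of $L^1(I;C_0(\Om))$. Fatou's lemma gives $\mu\ge0$. Both measures are bounded by $C\mathfrak m$, so $\mu_t$ and $\RR_t$ are singular for a.e.\ $t$. Since $|\TT(F_n)+\TT_n^\hy|\le C_0(e(F_n)+e_n^\hy)$, we have $|\TT(F)+\RR|\le C_0(e(F)+\mu)$. Taking singular parts gives \ref{D2}.

The stresses $\VS_n$ converge to $\VS(F,\sD u)$ in measure, and hence weakly in $L^{p'}$. By Lemma \ref{lem:first}\ref{Fb}, \ref{Fc} and $p>3$, the products $\rho_nu_n$, $\rho_nu_n\otimes u_n$, and $\rho_n|u_n|^2u_n$ converge in distributions to the expected limits. In view of \eqref{bounds} and \eqref{small}, equation \eqref{regeq} converges to \ref{D3}. Testing \eqref{energy} with nonnegative functions of time and using lower semicontinuity gives \eqref{globen}.

It remains to prove \eqref{locen}. Put $d_n\defas\VS_n:\sD u_n-\VS(F,\sD u):\sD u$, and let $\mathfrak d$ be a weak* limit of $d_n+\eps_n|\nabla^4u_n|^2$. It is nonnegative by Fatou's lemma. For large $C$, the positive part of $|d_n|-C|\sD u_n-\sD u|^p$ is bounded by $C(1+|\sD u|^p)$, and it tends to zero in measure. Hence $\mathfrak d\le C\mathfrak m$, so $\mathfrak d$ is singular.

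For $\phi\in C_c^\infty((0,T)\times\Om)$, we add \eqref{kinetic} with $b=0$ to the energy equations in \eqref{transport}. By \eqref{bounds} and \eqref{small},
\begin{align*}
\int_I\!\int_\Om&\big(\tfrac12\rho_n|u_n|^2+e(F_n)+e_n^\hy\big)(\partial_t\phi+u_n\cdot\nabla\phi)-\sigma_n:(u_n\otimes\nabla\phi)\\
&\qquad-\phi\big((\VS_n+G_n):\sD u_n+\eps_n|\nabla^4u_n|^2\big)\di x\di t\longrightarrow0 .
\end{align*}
Every term converges, because $u_n\to u$ strongly in $L^p(I;C(\overline\Om))$. The limit is \eqref{locen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Existence follows from Proposition \ref{prop:reg} with $\eps_n=1/n$ and $\kappa_n=0$, together with Theorem \ref{thm:compact}.

Let $(y,u)$ be any generalized solution, and let $(\bar u,\bar F)$ be a strong solution on $[0,T_*]$ with the same data. Put $w\defas u-\bar u$, $\bar\rho\defas1/\det\bar F$, and $\bar a\defas\partial_t\bar u+(\bar u\cdot\nabla)\bar u$. Apply Lemma \ref{lem:psi} to the range of $\bar F$, and set
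\[
\mathcal R(t)\defas\int_\Om\rho\big(\tfrac12|w|^2+\Psi(F,\bar F)\big)\di x+\mu_t(\Om).
\]
We may test \ref{D3} with $\bar u$. Indeed, cutting off $\bar u$ near $\partial\Om$ produces test functions whose gradients are uniformly bounded and converge everywhere in $\Om$. By \ref{D1} and the chain rule in material coordinates, the function $B\defas\Psi-W$ satisfies
\begin{align*}
\frac{\di}{\di t}\int_\Om\rho\big(\tfrac12|\bar u|^2+B(F,\bar F)\big)\di x
=\int_\Om\rho\Big(&\bar u\cdot\big(\bar a+(w\cdot\nabla)\bar u\big)+\partial_FB\,F^T:\nabla u\\
&+\partial_{\bar F}B:\big(\nabla\bar u\,\bar F+(w\cdot\nabla)\bar F\big)\Big)\di x .
\end{align*}
The equation for the strong solution, tested with $w$, reads
\[
0=\int_\Om\bar\rho\,\bar a\cdot w+\big(\TT(\bar F)+\VS(\bar F,\sD\bar u)+G\big):\nabla w\di x .
\]
We integrate these two identities in time, add them to \eqref{globen}, and subtract \ref{D3} tested with $\bar u$. For a.e.\ $t\le T_*$, this gives
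\begin{align*}
&\mathcal R(t)+\int_0^t\!\!\int_\Om\big(\VS(F,\sD u)-\VS(\bar F,\sD\bar u)\big):\sD w\di x\di t'\le\int_0^t\!\!\int_\Om\nabla\bar u:\di\RR_{t'}\di t'\\
&\quad+\int_0^t\!\!\int_\Om(\bar\rho-\rho)\bar a\cdot w+\rho(\Theta-w\otimes w):\nabla\bar u+\mathcal N:\nabla w+\rho\,\partial_{\bar F}\Psi:(w\cdot\nabla)\bar F\di x\di t'.
\end{align*}
We have $|\rho-\bar\rho|\le C(1+\rho)\sqrt\beta$ and $(1+\rho)\beta\le C\rho\Psi$. By \eqref{psi1} and \ref{D2}, for each $\theta>0$ the right-hand side is at most
\[
\theta\int_0^t\|w\|_{H^1}^2\di t'+C_\theta\int_0^t\mathcal R\di t'.
\]
For small $\theta$, the first term is absorbed by \eqref{psi3} and Korn's inequality. Gronwall's lemma gives $\mathcal R=0$. Hence $u=\bar u$, $F=\bar F$, $\mu=0$, and $\RR=0$.
\end{proof}

\section{Formation of a singular stress: Proof of Theorem \ref{thm:example}}\label{sec:example}

We twist a small ball at negligible energy cost and then draw it out into a filament of finite length. All motions will preserve volume, so $\rho=1$ and $\TT(F)=FF^T-\Id$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. Fix $m_1>m$ and $\eta>0$ with $2(1+\eta)m_1<3$.

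\textit{Step 1 (The velocity):}
Let $\mathsf A\defas\diag(1,-\frac12,-\frac12)$ and $\Pi(x)\defas\frac13\mathsf Ax\times x$, so that $\curl\Pi=\mathsf Ax$. Take a smooth $\chi_0\colon\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\chi(x)\defas\chi_0(N^{-1}\log|x|)$ and $U\defas\curl(\chi\Pi)$. Then $U$ is smooth and divergence free, it is supported in some ball $B_R$, and $U(x)=\mathsf Ax$ on $B_2$. Moreover, $\nabla U=\chi\mathsf A+O(1/N)$. We fix $N$ so large that
\begin{equation}\label{onesided}
v\cdot\nabla U(x)v\le(1+\eta)|v|^2\qquad\text{for all }x,v\in\R^3 .
\end{equation}
Fix an integer $k\ge p$ and set
\[
r_n\defas n^{-2},\qquad l(t)\defas c_0t^k,\qquad l_n\defas r_n+l,\qquad u_n(t,x)\defas\dot l(t)\,U\big(x/l_n(t)\big).
\]
For small $c_0$ and large $n$, these fields are supported in a fixed compact subset of $\Om$. They vanish at $t=0$. Since $\dot l\le Cl_n^{1-1/k}$, and $|x|\le Rl_n$ on the support,
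\[
|\nabla u_n|\le C|x|^{-1/k},\qquad|\VS_n|\le C(1+|x|^{-1}),\qquad|\partial_tu_n+(u_n\cdot\nabla)u_n|\le C .
\]
These quantities converge pointwise for $t>0$. Hence the viscous stresses and the accelerations converge in $L^m(I\times\Om)$.

\textit{Step 2 (The data):}
Let $Q(\alpha)$ be the rotation by the angle $\alpha$ about $\mathbf e_3$. Fix $0\ne\vartheta\in C_c^\infty((0,1))$ and put
\[
\psi_n(Z)\defas Q\big(n\vartheta(|Z|)\big)Z,\qquad y_{0,n}(X)\defas r_n\psi_n(X/r_n).
\]
The map $\psi_n$ is a volume-preserving diffeomorphism which preserves $|Z|$. It satisfies $|\nabla^2\psi_n|\le Cn^2$ and
\begin{equation}\label{twist}
\nabla\psi_n=Q\big(n\vartheta(|Z|)\big)+n\vartheta'(|Z|)\,(\mathbf e_3\times\psi_n)\otimes\frac Z{|Z|}.
\end{equation}
The map $y_{0,n}$ is the identity outside $B_{r_n}$, and its energy in $B_{r_n}$ is at most $Cn^2r_n^3\to0$. So the initial data satisfy \eqref{data}. Let $y_n$ solve $\partial_ty_n=u_n\circ y_n$ with $y_n(0)=y_{0,n}$, and define $g_n$ by \eqref{system}. It remains to prove that $\diver(F_nF_n^T)$ converges in $L^m(I;W^{-1,m})$ and to compute $\RR$. We write $F_nF_n^T=P_n^{\rm in}+P_n^{\rm out}$, where $P_n^{\rm in}$ is the restriction to $y_n(t,B_{r_n})$.

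\textit{Step 3 (The outer stress):}
A point with $|X|\ge r_n$ is at rest as long as $Rl_n(t)\le|X|$. Afterwards, by \eqref{onesided}, lengths near it grow at a logarithmic rate of at most $(1+\eta)\dot l_n/l_n$. Thus $|\nabla y_n(t,X)|\le C|X|^{-1-\eta}$. It follows that $P_n^{\rm out}$ is bounded in $L^\infty(I;L^{m_1})$.

For $X\ne0$, let $\Xi(\tau,X)$ solve $\partial_\tau\Xi=U(\Xi/\tau)$, with $\Xi=X$ for $0<\tau\le|X|/R$. Then $y_n(t,X)=\Xi(l_n(t),X)$ whenever $|X|\ge Rr_n$. The map $\Xi$ is smooth. For $t>0$, the map $\Xi(l(t),\cdot)$ is a volume-preserving diffeomorphism of $\Om\setminus\{0\}$ onto an open subset of $\Om$ of full measure. By the inverse function theorem, $P_n^{\rm out}(t)\to FF^T(t)$ pointwise on this set. Since $m_1>m$, we conclude that $P_n^{\rm out}\to FF^T$ in $L^m(I\times\Om)$.

\textit{Step 4 (The filament):}
Let $\mathsf M_n(t)\defas\diag\big(l_n/r_n,\sqrt{r_n/l_n},\sqrt{r_n/l_n}\big)$. The ellipsoid $\mathsf M_nB_{r_n}$ lies in $B_{l_n}$, where $u_n=(\dot l_n/l_n)\mathsf Ax$. Therefore
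\[
y_n(t,X)=r_n\mathsf M_n(t)\,\psi_n(X/r_n)\quad\text{for }|X|\le r_n,\qquad r_n\mathsf M_n(t)\to l(t)\,\mathbf e_1\otimes\mathbf e_1 .
\]
For a test function $z$, an integration by parts gives
\[
\Big|\int_\Om P_n^{\rm in}:\nabla z\di x\Big|=\Big|\int_{B_{r_n}}\nabla y_n:\nabla(z\circ y_n)\di X\Big|
\le\|z\|_{L^\infty}\Big(\int_{B_{r_n}}|\Delta y_n|\di X+\int_{\partial B_{r_n}}|\nabla y_n|\di\mathcal H^2\Big).
\]
The last bracket is at most $C(r_nn^2+r_n)\le C$. So $\diver P_n^{\rm in}(t)$ is bounded in the space of measures, uniformly in $n$ and $t$.

Next, let $f$ be continuous. Since $r_n=n^{-2}$,
\[
\int_\Om fP_n^{\rm in}\di x=\int_{B_1}f(r_n\mathsf M_n\psi_n)\,(r_n\mathsf M_n)\,\frac{\nabla\psi_n\nabla\psi_n^T}{n^2}\,(r_n\mathsf M_n)\di Z .
\]
We insert \eqref{twist} and take $\psi_n(Z)$ as the new variable. This shows that $P_n^{\rm in}(t)$ converges weakly* to the measure $\RR_t$ given by
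\[
\int_\Om f\di\RR_t=l(t)^2\,\mathbf e_1\otimes\mathbf e_1\int_{B_1}f\big(l(t)Z_1\mathbf e_1\big)\,\vartheta'(|Z|)^2Z_2^2\di Z .
\]
As $m<\frac32$, measures embed compactly into $W^{-1,m}(\Om)$. By dominated convergence in time, $\diver P_n^{\rm in}\to\diver\RR$ in $L^m(I;W^{-1,m})$. Together with Steps 1 and 3, this proves that $g_n$ converges as required in \eqref{data}.

For $t>0$, the measure $\RR_t$ is supported on the segment $[-l(t),l(t)]\mathbf e_1$. If a test function $z$ equals $x$ near this segment, then $\int\nabla z:\di\RR_t=\tr\RR_t(\Om)>0$. Hence $\diver\RR_t\ne0$. \qed

\appendix
\section{The localized kinetic energy}

We prove the identity used in Sections \ref{sec:reg}--\ref{sec:limit}.

\begin{lemma}[Kinetic energy relative to an affine field]\label{lem:kinetic}
Let $(y,u)$ be a regular solution. Then $u\in C(I;L^2(\Om))$. Let $\phi\in W^{1,p}(I;C^4(\overline\Om))$, and let $b(t,x)$ be affine in $x$ with absolutely continuous coefficients. Assume that $b=0$ or that $\phi$ vanishes near $I\times\partial\Om$. Then $z\defas u-b$ satisfies, for all $t\in I$,
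\begin{equation}\label{kinetic}
\begin{aligned}
\Big[\frac12\int_\Om\rho\phi|z|^2\di x\Big]_0^t&+\int_0^t\!\!\int_\Om\sigma:\nabla(\phi z)+\HH:\nabla^2(\phi z)+\eps\nabla^4u:\nabla^4(\phi z)\di x\di t'\\
&=\int_0^t\!\!\int_\Om\rho\Big(\frac12|z|^2D_t\phi-\phi\,z\cdot D_tb\Big)\di x\di t'.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The density $\rho$ is bounded above and below and lies in $H^1(I;L^\infty)$. By \eqref{regeq}, $\partial_t(\rho u)$ belongs to the dual of $\mathcal V\defas L^p(I;W_0^{1,p})\cap L^2(I;H^4_0)$. Extend $\rho$ and $u$ by even reflection across $t=0$ and $t=T$, and let $(\cdot)^\theta$ denote mollification in time. Friedrichs' commutator lemma gives
\[
\partial_t\big((\rho u)^\theta-\rho u^\theta\big)\to0\qquad\text{in }L^1(I;L^2).
\]
Moreover, $u^\theta\to u$ in $\mathcal V$, and $u^\theta$ is bounded in $L^\infty(I;L^2)$. It follows that the time derivative of $\int_\Om\rho|u^\theta-u^{\theta'}|^2\di x$ tends to zero in $L^1(I)$ as $\theta,\theta'\to0$. Hence $u^\theta\to u$ in $C(I;L^2)$. Passing to the limit in the chain rule for $u^\theta$, we obtain
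\[
\int_0^t\langle\partial_t(\rho u),\phi u\rangle\di t'=\Big[\frac12\int_\Om\rho\phi|u|^2\di x\Big]_0^t+\frac12\int_0^t\!\!\int_\Om(\phi\,\partial_t\rho-\rho\,\partial_t\phi)|u|^2\di x\di t'.
\]
Testing \eqref{regeq} with $\phi u$ and using the continuity equation now gives \eqref{kinetic} for $b=0$. For general $b$, subtract \eqref{regeq} tested with $\phi b$, and add the continuity equation tested with $\frac12\phi|b|^2$.
\end{proof}

\end{document}
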